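\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sJ}{\mathsf J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Es}{E_{\mathrm{spin}}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{Spectral gap for the two-leg Heisenberg ladder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the antiferromagnetic Heisenberg ladder with two legs has a unique ground state and a spectral gap uniform in its length, for every spin $S$ and every rung coupling $J_\perp>0$. For $S=\frac12$ this confirms a 1993 prediction of Barnes, Dagotto, Riera and Swanson. More generally, we establish a spin gap for two identical Heisenberg strips, with couplings of arbitrary signs, that are joined by antiferromagnetic rungs. From the rungs we extract a weak random $SU(2)$ gauge field. Given its gauge orbit, this field is a classical two-dimensional spin system at low temperature. We show that this system is disordered by a spin wave argument that gains from every scale, as does that of Ding, Huang and Yang for the classical Heisenberg model.
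\end{abstract}

\section{Introduction}

Fix $S\in\{\frac12,1,\frac32,\dots\}$ and attach to each vertex of $\{1,\dots,L\}\times\{1,2\}$ a quantum spin $\bS_{x,i}=(S^1_{x,i},S^2_{x,i},S^3_{x,i})$ of size $S$. For $J,J_\perp>0$, the two-leg Heisenberg ladder has the Hamiltonian
\begin{equation}\label{eq:ladder}
H=J\sum_x\sum_{i=1,2}\bS_{x,i}\cdot\bS_{x+1,i}+J_\perp\sum_{x=1}^L\bS_{x,1}\cdot\bS_{x,2}.
\end{equation}
The first sum runs over $1\le x<L$ for the open ladder, and over $x\in\Z/L\Z$ with $L\ge4$ even for the periodic one. We write $E_0\le E_1\le\cdots$ for the eigenvalues, repeated according to multiplicity.

Our main result is that any positive rung coupling opens a gap. This was predicted for $S=\frac12$ in~\cite{BDRS}, and for general $S$ in~\cite{Sen,Sie}.

\begin{theorem}\label{thm:ladder}
For all $S$ and all $J,J_\perp>0$ there is $c>0$ such that every open or periodic ladder satisfies
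\[
E_1-E_0\ge c.
\]
In particular the ground state is unique. Its correlations satisfy $|\langle\bS_{x,i}\cdot\bS_{y,j}\rangle|\le c^{-1}e^{-c\dist(x,y)}$.
\end{theorem}

\begin{remark}
For half-odd-integer $S$ the conclusion fails at $J_\perp=0$, by~\cite{LSM,AL}. We make no attempt to find the true size of the gap. It is expected to be essentially linear in $J_\perp$ as $J_\perp\to0$ for $S=\frac12$, and exponentially small as $S\to\infty$.
\end{remark}

We deduce Theorem~\ref{thm:ladder} from a result on \emph{double strips}. Let $V$ be a disjoint union of \emph{columns} $V_1,\dots,V_L$, each with at most $n$ sites. Place a spin of size $S$ at each point of $V\times\{1,2\}$, and let
\begin{equation}\label{eq:strip}
H=\sum_{\{u,v\}\subset V}J_{uv}\sum_{i=1,2}\bS_{u,i}\cdot\bS_{v,i}+\sum_{v\in V}K_v\,\bS_{v,1}\cdot\bS_{v,2},
\qquad |J_{uv}|\le J_0,\quad 1\le K_v\le J_0.
\end{equation}
Here $J_{uv}=0$ unless $u,v$ are distinct sites in the same column or in adjacent columns. The total spin takes integer values, and $\Es$ denotes the lowest energy among states of nonzero total spin.

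\begin{theorem}\label{thm:strip}
There is $c=c(S,n,J_0)>0$ such that every Hamiltonian~\eqref{eq:strip} satisfies
\begin{equation}\label{eq:spingap}
\Es-E_0\ge c.
\end{equation}
If in addition all $J_{uv}\ge0$ and the pairs with $J_{uv}>0$ form a bipartite graph, then $E_1-E_0\ge c$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:strip} gives the full gap for the four-leg tube and for bilayer strips of any width. The bound~\eqref{eq:spingap} also allows frustrated, ferromagnetic or disordered layers. We do need every site to be coupled to its mirror image. Thus the planar ladder with $2n\ge4$ legs is covered only after adding an arbitrarily weak antiferromagnetic coupling between legs $j$ and $2n+1-j$ for each $j<n$. Without these couplings we prove nothing about it, nor about the single chain of integer spin.
\end{remark}

We next review earlier work and explain which ideas we take from it.

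Haldane~\cite{Hal} argued that an antiferromagnetic chain is described by the $O(3)$ sigma model, with a topological term that is trivial for integer spin. In that case Polyakov's mass generation~\cite{Pol} should produce a gap. For ladders the term is trivial when the number of legs is even~\cite{Sen,Sie}. The predicted gap is well supported by numerics and by bosonization~\cite{BDRS,SNT,RX}; see~\cite{DR} for a survey. For an odd number of half-odd-integer legs, a unique gapped ground state is excluded by the Lieb--Schultz--Mattis argument~\cite{LSM,AL,Rojo}.

Gaps have been much harder to prove. For fixed $S$ and sufficiently large $J_\perp/J$, Theorem~\ref{thm:ladder} follows by perturbing the product of rung singlets, see e.g.~\cite{Yar}. Recently OpenAI~\cite{OAIh} gave a computer-assisted proof of the gap of the spin-one chain, based on a finite-size criterion. Lu~\cite{Lu} used this criterion to certify seven further chains and ladders. Grover~\cite{Gro} extended it to higher dimensions and treated the spin-$\frac12$ bilayer for $J/J_\perp\le\frac1{10}$. Such a certificate involves a computation at about the correlation length, which is expected to diverge as $S\to\infty$ and, for $S=\frac12$, as $J_\perp\to0$. To our knowledge neither regime has been reached before. Our proof uses no numerical input.

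Polyakov's prediction for the classical $O(N)$ model was proved by OpenAI~\cite{OAIo} and by Ding, Huang and Yang~\cite{DHY}. Our argument resembles in outline the mechanism of~\cite{DHY}. There, a part of the randomness of arbitrarily small intensity is split off, and conditioning leaves a classical spin system in a random environment. Every box of every scale can carry a defect, at a cost that depends neither on the scale nor on the boundary condition. Summed over many scales, these defects make a spin wave across an annulus cheap, and coarse graining then gives exponential decay. One point in common is that weakness of the perturbation is paid for only in the number of scales.

There are three difficulties in bringing a spin wave argument to the ladder. The first and main one is that a quantum antiferromagnet has no evident classical spins to rotate, since its coherent state integral has complex weights. The obstruction is real, as the gapless spin-$\frac12$ chain shows. In Section~\ref{sec:cp} we write $e^{-\tau H}$ \emph{exactly} as an average of gauge covariant, completely positive maps over a weak random $SU(2)$ connection. Given its gauge orbit, the connection is a nearest-neighbor classical system with positive weights, and all of the quantum problem is absorbed into the law of the orbit. This construction builds on reflection positivity in the matrix form of~\cite{KLS}. It has features in common with the use of a positive gauge field measure in~\cite{VW}, and with the proof that high-temperature Gibbs states are separable~\cite{BLMT}.

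The second difficulty is that this classical system is frustrated, so the loop soups and the FKG inequality of~\cite{DHY} are unavailable. We build the defects instead from rotations about two non-commuting axes. This device, and the nonnegative square that it produces, come from~\cite{OAIo}. Our Theorem~\ref{thm:annulus} is a version for general interactions of the annulus estimate proved there. In a related direction, \cite{Osh} proves superpolynomial decay for the $\mathbb{RP}^2$ and $\mathbb{RP}^3$ models, and~\cite{Pei} describes a disagreement coupling of OpenAI for the $O(4)$ model. We need exponential decay in every environment, and we obtain it by coarse graining with smoothed fluxes.

The third difficulty is that a symmetry argument cannot see singlet excitations. In Section~\ref{sec:ly} we exclude them using the Lee--Yang property~\cite{Asa,SF}. This property was recently used to prove gaps in an external field~\cite{RT,BGLW}. The principle that it lets two-point functions control higher correlations goes back to Newman~\cite{New}.

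\section{Preliminaries}

Constants $c,C$, and those implicit in $O(\cdot)$, may change from line to line, while $C_1,C_2$ are fixed. Outside Section~\ref{sec:ly} they never depend on $L$. On $\Z^2$ we use the $\ell^\infty$ distance, and $\Lambda_m=\{x:|x|\le m\}$.

\subsection{Matrix representation}

Let $\mathcal K=\bigotimes_{v\in V}\mathbb C^{2S+1}$, with spin operators $S^a_v$. We identify the Hilbert space of~\eqref{eq:strip} with the space of matrices $Y$ on $\mathcal K$, with the Hilbert--Schmidt product, through $S^a_{v,1}Y=S^a_vY$ and $S^a_{v,2}Y=-YS^a_v$. Write $A\odot B$ for the map $Y\mapsto AYB^*$. Then
\begin{equation}\label{eq:matrix}
-H=\sum_{x=1}^L\mathcal N_x-h\odot1-1\odot h,\qquad
h=\sum_{\{u,v\}}J_{uv}\bS_u\cdot\bS_v,\qquad
\mathcal N_x=\sum_{v\in V_x}\sum_{a=1}^3K_v\,S_v^a\odot S_v^a .
\end{equation}
A map $\Psi$ is \emph{completely positive}, written $\Psi\succeq0$, if it is a sum of maps $A\odot A$. These maps form a closed cone, stable under composition and tensor products. We write $\Psi\succeq\Psi'$ for $\Psi-\Psi'\succeq0$. Since $\|A\odot A\|\le\tr AA^*$, the operator norm satisfies
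\begin{equation}\label{eq:cpnorm}
\|\Psi\|\le\tr\Psi(\mathbf 1)\qquad\text{for }\Psi\succeq0,
\end{equation}
where $\mathbf 1$ is the identity matrix. We also have the Cauchy--Schwarz inequality
\begin{equation}\label{eq:cs}
\Big(\sum_ic_iA_i\Big)\odot\Big(\sum_ic_iA_i\Big)\preceq\Big(\sum_i|c_i|^2\Big)\sum_iA_i\odot A_i .
\end{equation}

\subsection{Rotations and noise}

Let $G=SU(2)$, with normalized Haar measure. Let $T^a=-\frac i2\sigma^a$, where $\sigma^a$ are the Pauli matrices, and let $R:G\to SO(3)$ be the adjoint representation in this basis. The vector fields $X^af(g)=\frac d{dt}f(e^{-tT^a}g)|_{t=0}$ satisfy $[X^a,X^b]=\sum_c\epsilon_{abc}X^c$. The Laplacian $\Delta=\sum_a(X^a)^2$ commutes with left and right translations, and equals $-j(j+1)$ on matrix elements of spin $j$.

A \emph{connection} on a graph assigns $U_e\in G$ to each oriented edge $e=(x,y)$, with inversion under reversal. A $G$-valued function $g$ on the vertices acts by the \emph{gauge transformation} $U^g_e=g_xU_eg_y^{-1}$.

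For $\epsilon\in(0,1]$ let $\nu$ be the class function on $G$ solving $(1-\epsilon\Delta)^4\nu=\delta_1$. Thus
\begin{equation}\label{eq:nu}
\int\nu\,(1-\epsilon\Delta)^4f\,dg=f(1)\qquad\text{for smooth }f.
\end{equation}
In terms of the heat kernel $p_t$ and the characters $\chi_j$,
\[
\nu=\frac16\int_0^\infty t^3e^{-t}p_{\epsilon t}\,dt=\sum_j\frac{(2j+1)\chi_j}{(1+\epsilon j(j+1))^4}.
\]
The first formula shows that $\nu$ is a strictly positive probability density. In the second, the fourth derivatives of the $j$-th term are $O(j^{-2})$. Hence $\log\nu\in C^4(G)$.

For $g\in G^L$, let $\pi(g)$ be the unitary on $\mathcal K$ that rotates the spins of $V_x$ by $g_x$. Then $\cR_g=\pi(g)\odot\pi(g)$ rotates both layers. With $\mathbf L_x=\sum_{v\in V_x}(\bS_{v,1}+\bS_{v,2})$, set
\begin{equation}\label{eq:P}
\cP=\int\cR_g\prod_x\nu(g_x)\,dg=\prod_x(1+\epsilon\mathbf L_x^2)^{-4}.
\end{equation}
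This is an invertible contraction. It commutes with every $\cR_g$ and fixes $\mathbf 1$.

\subsection{Classical spin systems}\label{sec:classical}

Orient the edges of $\Z^2$ to the right and upwards. A \emph{$\beta$-interaction} is a family of real $C^4$ functions $\sV_e(g_x,g_y)$, $e=(x,y)$, whose derivatives of order at most four are bounded by $\beta$, and such that
\[
\sV_e(\gamma g_x,\gamma g_y)=\sV_e(g_x,g_y)\qquad\text{for all }\gamma\in G .
\]
For a finite set $\Lambda$, spins $\xi$ outside $\Lambda$ and a connection $U$, let
\[
\sH_U(g)=\sum_{e\cap\Lambda\ne\emptyset}\sV_e(g_x,U_eg_y),\qquad Z^\xi_\Lambda(U)=\int e^{-\sH_U}\prod_{x\in\Lambda}dg_x,
\]
with $g=\xi$ off $\Lambda$. When $U\equiv1$ we drop it from the notation and write $\E^\xi_\Lambda$ for the Gibbs expectation. Every gauge transformation $\gamma$ satisfies
\begin{equation}\label{eq:gauge}
\sH_{U^\gamma}(\gamma g)=\sH_U(g).
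\end{equation}

Let $X^a_x$ act on $g_x$. The \emph{current} on $e=(x,y)$ is $\sJ^a_e=X^a_y\sV_e=-X_x^a\sV_e$. It is a \emph{vector observable}, meaning that $\sJ_e(\gamma g)=R(\gamma)\sJ_e(g)$ for constant $\gamma$. For functions $\phi$ on sites and $\omega$ on edges, put
\[
d\phi_e=\phi(y)-\phi(x),\qquad X^a(\phi)=\sum_x\phi(x)X^a_x,\qquad\sJ^a(\omega)=\sum_e\omega_e\sJ^a_e .
\]
If $\phi$ is supported in $\Lambda$, then $X^a(\phi)\sH=\sJ^a(d\phi)$, and integration by parts gives
\begin{equation}\label{eq:ibp}
\E^\xi_\Lambda[X^a(\phi)F]=\E^\xi_\Lambda[F\,\sJ^a(d\phi)].
\end{equation}

\section{A Lee--Yang bound for singlet excitations}\label{sec:ly}

In this section we reduce the full gap to the spin gap. The graph is fixed throughout, and constants may depend on it.

\begin{theorem}\label{thm:ly}
Let $H=\sum J_{uv}\bS_u\cdot\bS_v$, with $J_{uv}\ge0$, be a spin-$S$ Hamiltonian on a finite bipartite graph whose two classes have equal size. Then $E_1\ge\Es$.
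\end{theorem}

Subtract a constant so that $E_0=0$. Rotate the spins of one class by $\pi$ about the second axis, and realize each spin as the symmetric subspace of $2S$ qubits. Up to a constant, $-H$ becomes a nonnegative combination of two-qubit operators $|\psi\rangle\langle\psi|$ with $\psi=|00\rangle+|11\rangle$. In particular $e^{-tH}$ is symmetric, has nonnegative entries, and commutes with the flip of all qubits. For complex vectors $a=(a_v)$ and $b=(b_v)$, define
\[
\varphi(a)=\bigotimes_v\big(e^{a_v/2}|0\rangle+e^{-a_v/2}|1\rangle\big)^{\otimes2S},\qquad F_t(a,b)=\varphi(a)^{\mathsf T}e^{-tH}\varphi(b).
\]
The next lemma is a form of the Asano--Suzuki--Fisher theorem~\cite{Asa,SF}; see also~\cite{WBGL}. We include the proof.

\begin{lemma}\label{lem:ly}
If all $a_v,b_v$ have nonnegative real parts and $F_t(a,b)\ne0$, then $\operatorname{Re}\partial_{a_v}\log F_t(a,b)\ge0$ for every $v$.
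\end{lemma}

\begin{proof}
Call a matrix $A$ on qubits \emph{stable} if its entries are nonnegative and $P_A(z,w)=\sum A_{\sigma\sigma'}z^\sigma w^{\sigma'}$ has no zero in the open unit polydisc. The identity is stable, and so are tensor products of stable matrices.

For $c\ge0$, the matrix $1+c|\psi\rangle\langle\psi|$ has polynomial $(1+z_1w_1)(1+z_2w_2)+c(1+z_1z_2)(1+w_1w_2)$. Substitute $\frac{1-p}{1+p}$ for each variable, and replace $p$ by $1/p$ in the cases of $w_1$ and $z_2$. Up to a nonzero factor we get
\[
q(p)=(p_1+p_2)(p_3+p_4)+c(p_1+p_3)(p_2+p_4),\qquad\operatorname{Re}p_i>0.
\]
The real quadratic form $q$ has exactly one positive eigenvalue, and $q(\operatorname{Re}p)>0$. If $q(p)=0$, then $\operatorname{Im}p$ is $q$-orthogonal to $\operatorname{Re}p$ and $q(\operatorname{Im}p)=q(\operatorname{Re}p)>0$, which is impossible. So this matrix is stable.

Products of stable matrices are stable. Indeed, $P_{AB}$ arises from $P_A(z,y)P_B(y',w)$ by repeating the contraction $\alpha_0+\alpha_1y_i+\alpha_2y_i'+\alpha_3y_iy_i'\mapsto\alpha_0+\alpha_3$. Setting $y_i=y_i'$ shows that $\alpha_0\ne0$ and $|\alpha_3|\le|\alpha_0|$. Hence $\alpha_0+\zeta\alpha_3$ has no zero for $0<\zeta<1$. By Hurwitz's theorem the same holds for $\zeta=1$, since the constant term is positive. Trotter's formula and Hurwitz's theorem now show that $e^{-tH}$ is stable.

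It follows that $F_t(a,b)=e^{S\sum_v(a_v+b_v)}P(e^{-a},e^{-b})$, where $P$ has no zero in the open polydisc and has degree at most $2S$ in each variable. With $z=e^{-a_v}$, and $z_k$ the roots of $P$ in this variable,
\[
\partial_{a_v}\log F_t=S-\sum_k\frac z{z-z_k}.
\]
Each term of the sum has real part at most $\frac12$ when $|z|<1\le|z_k|$. The boundary cases follow by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ly}]
By Perron--Frobenius there is a ground state $\Omega$ with nonnegative coordinates. Then $\langle\Omega,\varphi(0)\rangle>0$, so $c\le F_t(0,0)\le C$ for all $t\ge0$. Fix $\lambda$ with entries in $[0,1]$ and put $f(s,s')=F_t(s\lambda,s'\lambda)/F_t(0,0)$. This is the moment generating function of a pair of random variables bounded uniformly in $t$. Their joint law is invariant under exchange and under a common change of sign. Hence $f$ is real at imaginary arguments, and $|f-1|\le\frac12$ for $|s|,|s'|\le2\delta$, with $\delta>0$ independent of $t$ and $\lambda$.

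Let $m=\partial_s\partial_{s'}\log f$. Then $m(0,0)=\langle\varphi',e^{-tH}\varphi'\rangle/F_t(0,0)$, where $\varphi'=\sum_v\lambda_vS^3_v\varphi(0)$. Before the rotation of one class, $\varphi(0)$ is the N\'eel state along the first axis, which has $S^1_{\rm tot}=0$. Thus $\varphi'$ is a sum of vectors with $S^1_{\rm tot}=\pm1$, and is orthogonal to all singlets. We conclude that $m(0,0)\le Ce^{-t\Es}$.

For real $|\alpha|\le\delta$, the function $s'\mapsto\operatorname{Re}\partial_s\log f(i\alpha,s')$ is harmonic on the right half of the disc $|s'|\le2\delta$. It is nonnegative by Lemma~\ref{lem:ly} and vanishes on the imaginary axis. Its inward normal derivative at $i\alpha'$ is $m(i\alpha,i\alpha')$. By the Poisson formula for the half-disc, these derivatives are comparable for $|\alpha'|\le\delta$. Using this once in each variable,
\[
0\le m(i\alpha,i\alpha')\le Cm(i\alpha,0)\le Cm(0,0)\le Ce^{-t\Es}.
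\]
Integrating in both variables, we obtain
\begin{equation}\label{eq:gram}
f(-i\delta,i\delta)-f(-i\delta,0)f(0,i\delta)=O(e^{-t\Es}).
\end{equation}

Up to the factor $F_t(0,0)^2$, the left side of~\eqref{eq:gram} is the Gram determinant of $\varphi(0)$ and $\varphi(i\delta\lambda)$ for the form $e^{-tH}$. Suppose that $\Omega'\perp\Omega$ is a unit eigenvector with energy $E<\Es$. By the Cauchy--Binet formula, the determinant is at least
\[
e^{-tE}\big|\langle\Omega,\varphi(0)\rangle\langle\Omega',\varphi(i\delta\lambda)\rangle-\langle\Omega',\varphi(0)\rangle\langle\Omega,\varphi(i\delta\lambda)\rangle\big|^2 .
\]
Letting $t\to\infty$, we find a nonzero combination of $\Omega$ and $\Omega'$ that is orthogonal to $\varphi(i\delta\lambda)$ for every $\lambda$. But these vectors span the Hilbert space, because their coordinates in the $S^3$ basis are nonzero multiples of distinct exponentials in $\lambda$. This contradiction proves the theorem.
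\end{proof}

\section{Extracting a gauge field from the rungs}\label{sec:cp}

Let $U=(U_1,\dots,U_{L-1})$ be a connection on the path of columns. Define $H(U)$ by~\eqref{eq:matrix}, with $\bS_u\cdot\bS_v$ replaced by $\bS_u\cdot R(U_x)\bS_v$ whenever $u\in V_x$ and $v\in V_{x+1}$. Then $H(U^g)=\cR_gH(U)\cR_g^{-1}$. Let $\Delta_x$ be the Laplacian in $U_x$, and set
\[
\Phi(U)=\Big[\prod_{x=1}^{L-1}(1-\epsilon\Delta_x)^4\,e^{-\tau H(U)}\Big]\cP^{-1}.
\]
By~\eqref{eq:nu} and the invariance of $\Delta$,
\begin{equation}\label{eq:Phi}
\int\Phi(U)\prod_x\nu(U_x)\,dU=e^{-\tau H}\cP^{-1},\qquad\Phi(U^g)=\cR_g\Phi(U)\cR_g^{-1}.
\end{equation}
So $\Phi$ is the evolution with a small amount of noise removed. The following theorem says that the rungs supply enough noise to allow this.

\begin{theorem}\label{thm:cp}
There are $\tau,\epsilon\in(0,1]$, depending only on $S,n,J_0$, such that $\Phi(U)\succeq0$ for all $L$ and $U$.
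\end{theorem}

\subsection{Domination of words}

We call $s^a_v=\sqrt\tau S_v^a$ a \emph{letter}, and a product $w$ of $|w|$ letters a \emph{word}. Let $\cD_x=e^{\tau\mathcal N_x}\succeq0$, and let $\cD_I=\bigotimes_{x\in I}\cD_x$ for an interval $I$ of columns.

\begin{lemma}\label{lem:words}
There is $C_1=C_1(S)\ge1$ with the following property for all $\tau\le1$. If $\mathcal E=\sum c_{w,w'}\,w\odot w'$ involves only letters in $I$ and maps Hermitian matrices to Hermitian matrices, then
\[
\mathcal E\succeq-\Big(\sum|c_{w,w'}|\,C_1^{|w|+|w'|}\Big)\cD_I .
\]
\end{lemma}

\begin{proof}
We first show that $w\odot w\preceq C_1^{2|w|}\cD_I$. Both sides are tensor products over sites, so we may consider one site $v$. As $K_v\ge1$, its factor in $\cD_I$ dominates $\sum_w(w\odot w)/|w|!$, the sum being over words at $v$. By irreducibility there is $k_0=k_0(S)$ such that the words of length at most $k_0$ span all matrices. For these words the claim follows from $|w|!\le k_0^{|w|}$. A word of length $k>k_0$ has norm at most $\tau^{k/2}S^k$. It is therefore a combination of words of length at most $k_0$ with coefficients bounded by $C\tau^{(k-k_0)/2}S^k\le CS^k$, and the claim follows from~\eqref{eq:cs}.

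By the Hermiticity assumption, $\mathcal E=\frac12\sum(c_{w,w'}\,w\odot w'+\bar c_{w,w'}\,w'\odot w)$. It remains to apply
\[
c\,A\odot B+\bar c\,B\odot A\succeq-|c|\,(A\odot A+B\odot B)
\]
with $A=C_1^{-|w|}w$ and $B=C_1^{-|w'|}w'$.
\end{proof}

\subsection{A polymer expansion}

The couplings $J_{uv}$ need not be small compared with $K_v$. We therefore factor out the evolution of the two layers, after which $h$ enters only through commutators. Each commutator costs a factor $\tau$ but adds only one letter, so it gains $\sqrt\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Every connection on a path is a gauge transform of the trivial one. By~\eqref{eq:Phi}, it thus suffices to show that $\cM=(e^{\tau h}\odot e^{\tau h})\Phi(1)$ is completely positive.

\emph{Step 1: weights.} Let $z_x^{ab}=R(U_x)^{ab}-\delta^{ab}$, and let $\lambda$ be the functional $f\mapsto\prod_x(1-\epsilon\Delta_x)^4f|_{U=1}$. It is real, factorizes over $x$, and has $\lambda(1)=1$. A monomial $\mathsf m$ of degree $k$ in the entries of $z_x$ vanishes to order $k$ at $U_x=1$. So only the powers $(\epsilon\Delta_x)^j$ with $k\le2j\le8$ contribute to $\lambda(\mathsf m)$. Therefore $|\lambda(\mathsf m)|\le(C_2\sqrt\epsilon)^{\deg\mathsf m}$ for every monomial in the variables $z$, with an absolute constant $C_2$. Define
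\[
\wt(c\,\mathsf m\;w\odot w')=|c|\,(C_2\sqrt\epsilon)^{\deg\mathsf m}\,C_1^{|w|+|w'|},
\]
and extend $\wt$ additively to formal sums. This weight is submultiplicative, and applying $\lambda$ does not increase it.

\emph{Step 2: the interaction picture.} For $t\in[0,1]$ write $A(t)=e^{t\tau h}Ae^{-t\tau h}$. Also let $h_x^{ab}=\sum_{u\in V_x,v\in V_{x+1}}J_{uv}s^a_us^b_v$. The map $\mathcal Y(t)=(e^{t\tau h}\odot e^{t\tau h})e^{-t\tau H(U)}$ solves $\mathcal Y'=\mathcal B(t)\mathcal Y$, where
\[
\mathcal B(t)=\sum_{v,a}K_v\,s^a_v(t)\odot s^a_v(t)-\sum_{x,a,b}z_x^{ab}\big(h^{ab}_x(t)\odot1+1\odot h_x^{ab}(t)\big).
\]
Moreover $\cM=\lambda(\mathcal Y(1))\cP^{-1}$. The spin commutation relations give
\[
\tau[h,s^a_v]=i\sqrt\tau\sum_{u,b,c}J_{uv}\,\epsilon_{bac}\,s^b_us^c_v,
\]
and the absolute values of these coefficients sum to at most $6nJ_0\sqrt\tau$. Let $w$ be a letter, or one of the two-letter words in $h_x^{ab}$. By the Leibniz rule, the $k$-th term of $w(t)=\sum_k(t\tau)^k\operatorname{ad}_h^k(w)/k!$ is a combination of words of length $|w|+k$, with total absolute coefficient at most
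\begin{equation}\label{eq:comm}
(k+1)(6nJ_0\sqrt\tau)^k.
\end{equation}
In each of these words the letters occupy an interval of columns, which contains the columns of $w$.

We can thus write
\[
\mathcal B(t)=\sum_x\tau\mathcal N_x+\sum_X\mathcal B_X(t),
\]
where $\mathcal B_X(t)$ collects the remaining terms whose letters occupy exactly the interval $X$. The variables $z_x$ occur in $\mathcal B_X$ only if $\{x,x+1\}\subset X$. Each $\mathcal B_X$ is unchanged by $c\,w\odot w'\mapsto\bar c\,w'\odot w$, so it preserves Hermiticity. Every term of $\mathcal B_X$ has at least $|X|$ letters, and contains a commutator or a variable $z$. Hence, by~\eqref{eq:comm}, for any $\eta\in(0,1)$ and all sufficiently small $\tau$ and $\epsilon$,
\begin{equation}\label{eq:small}
\sum_{X\subset I}\eta^{-|X|}\wt(\mathcal B_X(t))\le|I|\qquad\text{for all intervals $I$ and all }t\in[0,1].
\end{equation}
We choose $\eta=\frac1{16}\exp(-3nJ_0C_1^2-1)$ and fix such a $\tau$. By~\eqref{eq:P}, $\cP^{-1}=\bigotimes_x(\mathrm{id}+\mathcal C_x)$, where $\mathcal C_x$ acts on column $x$ and preserves Hermiticity. After decreasing $\epsilon$ we also have $\wt(\mathcal C_x)\le\eta$.

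\emph{Step 3: polymers.} Expand $\mathcal Y(1)$ in its Dyson series, and expand the product $\cP^{-1}$. In each term, group the supports of the factors $\mathcal B_X$ and $\mathcal C_x$ into clusters connected by overlaps. The unions of these clusters are disjoint intervals. Factors with disjoint supports commute and share no variable $U_x$, so both the time-ordered integrals and $\lambda$ factorize. This gives
\begin{equation}\label{eq:polymer}
\cM=\sum_{\mathcal I}\ \bigotimes_{I\in\mathcal I}\mathcal E_I\otimes\bigotimes_{x\notin\bigcup\mathcal I}\cD_x,
\end{equation}
where $\mathcal I$ runs over families of disjoint intervals. Here $\mathcal E_I$ is the image under $\lambda$ of the sum of all terms supported in $I$ that have a single cluster, with union $I$. It preserves Hermiticity.

The supports in such a cluster have total size at least $|I|$. Using~\eqref{eq:small} and $\wt(\tau\mathcal N_x)\le3nJ_0C_1^2$, we get
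\[
\wt(\mathcal E_I)\le\eta^{|I|}\,2^{|I|}\,e^{(3nJ_0C_1^2+1)|I|}=8^{-|I|}.
\]
Lemma~\ref{lem:words} then gives $\mathcal E_I\succeq-8^{-|I|}\cD_I$.

\emph{Step 4: positivity.} Let $\cM_m$ be the sum~\eqref{eq:polymer} restricted to the first $m$ columns, with $\cM_0=1$. Then
\[
\cM_m=\cM_{m-1}\otimes\cD_m+\sum_{k=1}^m\cM_{m-k}\otimes\mathcal E_{(m-k,m]}.
\]
We claim that $\cM_m\succeq\frac12\cM_{m-1}\otimes\cD_m\succeq0$. If this holds for all smaller indices, then
\[
\cM_{m-k}\otimes\mathcal E_{(m-k,m]}\succeq-8^{-k}\,\cM_{m-k}\otimes\cD_{(m-k,m]}\succeq-8^{-k}2^{k-1}\,\cM_{m-1}\otimes\cD_m .
\]
As $\sum_{k\ge1}8^{-k}2^{k-1}=\frac16$, the claim follows by induction. In particular $\cM=\cM_L\succeq0$.
\end{proof}

\section{Spin waves assisted by defects at all scales}

Throughout this section we consider a $\beta$-interaction as in Section~\ref{sec:classical}. Constants depend only on $\beta$ unless stated otherwise. Let $\mathsf r(\theta)=e^{2\theta T^3}$ for $\theta\in\mathbb R/2\pi\Z$. We begin by deriving the main theorems from the following estimate.

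\begin{theorem}\label{thm:decay}
Let $\Sigma\subset\Lambda\subset\Z^2$ be finite and nonempty. Let $F$ be a continuous matrix-valued function of the spins in $\Sigma$, with $\|F\|\le1$ and $F(\mathsf r(\theta)g)=e^{-2i\theta}F(g)$. Then for every boundary condition $\xi$,
\[
\|\E^\xi_\Lambda F\|\le C^{|\Sigma|}e^{-c\dist(\Sigma,\Lambda^c)}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:strip} assuming Theorem~\ref{thm:decay}]
Take $\tau,\epsilon$ from Theorem~\ref{thm:cp}. Let $U$ be a connection on the rectangle $\{1,\dots,L\}\times\{1,\dots,N\}$. Write $U_{(t)}$ for its values along row $t$, and $U_{(t+1/2)}\in G^L$ for its values on the edges from row $t$ to row $t+1$. Set
\[
\Psi(U)=\Phi(U_{(1)})\,\cR_{U_{(3/2)}}\,\Phi(U_{(2)})\cdots\cR_{U_{(N-1/2)}}\,\Phi(U_{(N)}),\qquad\nu(U)=\prod_e\nu(U_e).
\]
Then $\Psi(U)\succeq0$. By~\eqref{eq:P} and~\eqref{eq:Phi},
\[
\int\nu(U)\Psi(U)\,dU=e^{-N\tau H}\cP^{-1},\qquad\Psi(U^g)=\cR_{g_{(1)}}\Psi(U)\cR_{g_{(N)}}^{-1},
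\]
where $g_{(t)}$ is the restriction of $g$ to row $t$. Let $\Pi$ be the projection onto $S^3_{\rm tot}=1$. Substituting $U^g$ for $U$ and averaging over $g$, we obtain
\begin{equation}\label{eq:orbit}
\Pi e^{-N\tau H}\cP^{-1}=\iint\nu(U^g)\;\Pi\cR_{g_{(1)}}\;\Psi(U)\,\cR_{g_{(N)}}^{-1}\,dg\,dU .
\end{equation}

For fixed $U$, the factor $\nu(U^g)$ is the Gibbs weight of $\sV_e=-\log\nu(g_xU_eg_y^{-1})$, with $\sV_e=0$ off the rectangle. Since $\log\nu$ is a $C^4$ class function, this is a $\beta$-interaction with $\beta$ depending only on $\epsilon$. Apply Theorem~\ref{thm:decay} to $F=\Pi\cR_{g_{(1)}}$, with $\Sigma$ the first row and $\Lambda$ its $(N-2)$-neighborhood. The last row lies outside $\Lambda$. Hence the norm of~\eqref{eq:orbit} is at most $C^Le^{-cN}$ times
\[
\iint\nu(U^g)\|\Psi(U)\|\,dg\,dU=\int\nu(U)\|\Psi(U)\|\,dU\le\tr\big(e^{-N\tau H}\mathbf 1\big)\le e^{-N\tau E_0}\dim\mathcal K .
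\]
Here we used the gauge invariance of $\|\Psi(U)\|$, then~\eqref{eq:cpnorm} and $\cP\mathbf 1=\mathbf 1$. On the other hand $\|\cP\|\le1$, so the norm of~\eqref{eq:orbit} is at least $\|\Pi e^{-N\tau H}\|=e^{-N\tau\Es}$. Letting $N\to\infty$ with $L$ fixed gives $\Es-E_0\ge c/\tau$.

Under the additional hypothesis the doubled graph is bipartite. Its classes have equal size, because the rungs match them. So the last assertion follows from Theorem~\ref{thm:ly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ladder}]
After division by $J_\perp$, the open ladder is a double strip with $n=1$. The periodic ladder is one with $n=2$, if we place $x$ and $L+1-x$ in the same column. Theorem~\ref{thm:strip} gives the gap. For bounded nearest-neighbor interactions on a graph of bounded degree, a simple lowest eigenvalue with a gap implies exponential decay of truncated correlations of single-site observables, with constants depending only on these bounds and the gap~\cite{HK,NS}. The ground state is a singlet, so $\langle\bS_{x,i}\rangle=0$, and the correlation bound follows.
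\end{proof}

Theorem~\ref{thm:decay} will follow by coarse graining from the fact that a large box hardly feels a smooth flux. Call a connection \emph{$\ell$-smooth} if its holonomy around every plaquette is within $4\ell^{-2}$ of $1$ in operator norm.

\begin{proposition}\label{prop:flux}
Let $U,U'$ be $\ell$-smooth connections that differ only on edges contained in $\Lambda_{2\ell-1}$. For all sufficiently large $\ell$ and every $\xi$,
\[
\big|\log Z^\xi_{\Lambda_{3\ell}}(U)-\log Z^\xi_{\Lambda_{3\ell}}(U')\big|\le C\ell^{-1/4}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:decay} assuming Proposition~\ref{prop:flux}]
Let $\delta>0$ be a small absolute constant. Fix a large odd $\ell$ for which the bound in Proposition~\ref{prop:flux} is at most $\delta$. Tile $\Z^2$ by $\ell\times\ell$ \emph{blocks}, and call a pair of blocks with a common side a \emph{bond}.

\emph{Step 1: smoothed twists.} Given angles $s=(s_b)$ in $\mathbb R/2\pi\Z$ indexed by the bonds, let $\sigma_e=s_b$ if $e$ joins the two blocks of $b$, and $\sigma_e=0$ otherwise. The curl of $\sigma$ vanishes except at the plaquettes $p$ where four blocks meet. Denote its value there by $\vartheta_p\in(-\pi,\pi]$.

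The $\ell\times\ell$ squares of plaquettes centered at these $p$ tile the plane. On the interior edges of each square, fix a real function $\alpha_p$ whose curl in that square is $\ell^{-2}-\mathbf 1_{\{p\}}$. This is possible because these values sum to zero. Define
\[
U(s)_e=\mathsf r\Big(\sigma_e+\sum_p\vartheta_p\,\alpha_p(e)\Big).
\]
This connection is $\ell$-smooth, and $U(0)\equiv1$. Let $z_b$ be a site adjacent to the middle of the common side of $b$, and let $Q_b=z_b+\Lambda_{3\ell}$. The angle $s_b$ affects $U(s)$ only inside $z_b+\Lambda_{2\ell-1}$. So changing $s_b$ changes the logarithm of the partition function of $Q_b$ by at most $\delta$, for every boundary condition.

Put $Z_F(s)=\int Fe^{-\sH_{U(s)}}\prod_{x\in\Lambda}dg_x$, and let $Z_1$ be the same integral without $F$. We must bound $\|Z_F(0)\|/Z_1(0)$.

\emph{Step 2: exploration.} Let $q=\lfloor\dist(\Sigma,\Lambda^c)/\ell\rfloor-11$. We may assume $q\ge1$. Let $A_0$ be the set of blocks within distance $5\ell$ of $\Sigma$, so that $|A_0|\le C|\Sigma|$.

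Starting from $A=A_0$, we build a binary tree. At each node, take the first untested bond with exactly one block in $A$, and branch by declaring it \emph{closed} or \emph{open}. If it is open, add its other block to $A$. Stop when $q$ bonds are open or no such bond is left. Along each branch at most $k=4(|A_0|+q)$ bonds are tested. All blocks of $A$ lie in $\Lambda$, and $Q_b\subset\Lambda\setminus\Sigma$ for every tested $b$.

Let $\mathsf E_b$ denote the uniform average over $s_b$. Splitting $1=\mathsf E_b+(1-\mathsf E_b)$ at each node gives
\begin{equation}\label{eq:tree}
Z_F=\sum_{\text{leaves}}\ \prod_{b\text{ open}}(1-\mathsf E_b)\prod_{b\text{ closed}}\mathsf E_b\ Z_F .
\end{equation}

Consider a leaf with fewer than $q$ open bonds. All bonds leaving $A$ are then closed. Take the gauge transformation equal to $\mathsf r(\theta)$ on the blocks of $A$ and to $1$ elsewhere. It shifts the angles of these bonds by $\pm\theta$, and preserves the other angles and all $\vartheta_p$. By~\eqref{eq:gauge} it multiplies $Z_F$ by $e^{-2i\theta}$. Since $\mathsf E_b$ is invariant under shifts, the leaf contributes zero.

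Now consider a leaf with $q$ open bonds. Among them choose a set $O$ of at least $c_0q$ bonds, with $c_0>0$ absolute, whose boxes $Q_b$ are at mutual distance at least two. Given the spins outside these boxes, the integral factorizes. For $b\in O$, only the partition function of $Q_b$ depends on $s_b$. Therefore
\[
\Big\|\prod_{b\in O}(1-\mathsf E_b)Z_F(s)\Big\|\le(e^\delta-1)^{c_0q}Z_1(s)\qquad\text{for all }s.
\]
At $s=0$, the remaining operators of the leaf integrate this function against a signed measure of total variation at most $2^q$. This measure is carried by angles that vanish on untested bonds, and for such angles $Z_1(s)\le e^{\delta k}Z_1(0)$. There are at most $2^k$ leaves, so~\eqref{eq:tree} yields
\[
\|Z_F(0)\|\le2^{k+q}e^{\delta k}(e^\delta-1)^{c_0q}Z_1(0)\le C^{|\Sigma|}e^{-q}Z_1(0),
\]
provided that $\delta$ was chosen small enough.
\end{proof}

It remains to prove Proposition~\ref{prop:flux}. Its proof rests on the following bound for the cost of twisting an annulus.

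\begin{theorem}\label{thm:annulus}
Let $m\ge1000$ and $A=\Lambda_{2m-1}\setminus\Lambda_m$, and let $\xi$ be a boundary condition. For $\gamma\in G$, let $Z(\gamma)$ be the partition function of $A$ after the spins of $\xi$ in $\Lambda_m$ are multiplied on the left by $\gamma$. Then
\[
\Delta Z\ge-\frac C{\log m}\,Z\qquad\text{on }G.
\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:flux} assuming Theorem~\ref{thm:annulus}]
\emph{Step 1: decay of the mean current.} Write $\varepsilon=C/\log m$ for the constant in Theorem~\ref{thm:annulus}, and assume $\varepsilon\le1$. The function $\Delta Z+\varepsilon Z$ is nonnegative and has integral $\varepsilon\int Z$. Integrating it against $R$, which satisfies $\Delta R=-2R$, gives $\|\int ZR\|\le\varepsilon\int Z$.

Let $F$ be a vector observable of the spins in $\Lambda_m$. Then $F'(\xi)=\E^\xi_{\Lambda_{2m-1}}F$ is a vector observable of the spins in $\Lambda_{2m}$. In the integral defining $F'$, multiply all spins in $\Lambda_m$ by $\gamma$ and average over $\gamma$. The energy inside $\Lambda_m$ is unchanged and $F$ becomes $R(\gamma)F$, so $\|F'\|_\infty\le\varepsilon\|F\|_\infty$. For large $m$ we have $\varepsilon\le2^{-5}$. Iterating over dyadic $m$ gives
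\begin{equation}\label{eq:current}
|\E^\xi_{x+\Lambda_\rho}\sJ_e|\le C\rho^{-5}\qquad\text{for all }e=(x,y),\ \rho\ge1\text{ and }\xi .
\end{equation}

\emph{Step 2: choice of gauge.} Suppose that all plaquette holonomies in a box of radius $\rho$ are $1+O(\ell^{-2})$. Gauge the connection to be trivial on a comb-shaped spanning tree. Each edge variable is then a product of $O(\rho)$ conjugated holonomies, so it is $1+O(\rho\ell^{-2})$.

Let $Q=\Lambda_{2\ell}$. By~\eqref{eq:gauge}, gauge transformations supported in $Q$ do not change $Z^\xi_{\Lambda_{3\ell}}$. Applying one to both connections, we may assume that $U=1+O(\ell^{-1})$ on $Q$. Choose also $\gamma:Q\to G$ with $(U')^\gamma=1+O(\ell^{-1})$ on $Q$. Along the boundary circuit $\partial Q$ we have $U=U'$, so $\gamma|_{\partial Q}$ is $O(\ell^{-1})$-Lipschitz.

The image of $\gamma|_{\partial Q}$ lies on a curve of bounded length in $G\cong\mathbb S^3$, and so it avoids a ball of radius $c$. Project stereographically from the center of this ball, extend each coordinate with the same Lipschitz constant, and project back. This gives an $O(\ell^{-1})$-Lipschitz map $\tilde\gamma:Q\to G$ equal to $\gamma$ on $\partial Q$. Replace $U'$ by its transform under $\tilde\gamma^{-1}\gamma$. Now both connections are $1+O(\ell^{-1})$ on $Q$, and they agree on $\partial Q$ and outside $Q$.

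\emph{Step 3: interpolation.} Let $U^t_e=\exp((1-t)\log U_e+t\log U'_e)$ on $Q$, and $U^t=U$ elsewhere. A plaquette holonomy in $Q$ equals $1$ plus the curl of the logarithms, up to $O(\ell^{-2})$. So all plaquette holonomies of $U^t$ are $1+O(\ell^{-2})$. With $\E_t$ the corresponding Gibbs expectation,
\begin{equation}\label{eq:interp}
\Big|\frac d{dt}\log Z^\xi_{\Lambda_{3\ell}}(U^t)\Big|\le\frac C\ell\sum_{e\subset Q}\big|\E_t\,\sJ_e(g_x,U_e^tg_y)\big| .
\end{equation}
For each $e$, condition on the spins outside $x+\Lambda_\rho$, where $\rho=\lfloor\ell^{1/4}\rfloor$. Pass to the comb gauge on $x+\Lambda_{\rho+1}$. This multiplies the current by a fixed rotation matrix. Replacing the connection by $1$ then changes the energy and the current by $O(\rho^3\ell^{-2})$. By~\eqref{eq:current}, each summand in~\eqref{eq:interp} is $O(\rho^3\ell^{-2}+\rho^{-5})=O(\ell^{-5/4})$. There are $O(\ell^2)$ summands, which proves the proposition.
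\end{proof}

We turn to Theorem~\ref{thm:annulus}. The usual spin wave gives only $\Delta Z\ge-CZ$, because it discards the second moment of the current. We will show that the defects of each scale force a certain amount of this second moment, and that together they cancel almost all of the cost.

\subsection{Boxes and defects}

Since $\xi$ is arbitrary, it suffices to bound $\Delta Z$ at $\gamma=1$. Write $\E=\E^\xi_A$. Let $f$ equal $1$ for $|x|\le4m/3$, equal $0$ for $|x|\ge5m/3$, and be linear in $|x|$ in between. In $Z(e^{-tT^c})$ substitute $g_x\mapsto e^{-tf(x)T^c}g_x$ and differentiate twice. This gives
\begin{equation}\label{eq:spinwave}
\frac{\Delta Z(1)}{Z(1)}=\sum_{c=1}^3\E\,\sJ^c(df)^2-\kappa,\qquad\kappa=\sum_{e=(x,y)}(df_e)^2\,\E\,\Delta_y\sV_e,
\end{equation}
where $\Delta_y$ acts on $g_y$. Note that $|\kappa|\le C$.

From now on $(a,b,c)$ denotes a cyclic permutation of $(1,2,3)$. For a real antisymmetric kernel $M$ supported in $A\times A$, define
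\[
D^c_M=\sum_{x,y}M(x,y)X^a_xX^b_y,\qquad W^c_M=e^{\sH}D_M^ce^{-\sH}.
\]
Integrating by parts twice,
\begin{equation}\label{eq:adj}
\E[W^c_MF]=\E[D^c_MF].
\end{equation}
On functions of the two spins of $e=(x,y)$, the operator $D^c_M$ acts as $M(x,y)\mathsf d^c_e$, where $\mathsf d_e^c=X^a_xX^b_y-X^b_xX^a_y$. Derivatives at $x$ commute with those at $y$, and $X_x\sV_e=-X_y\sV_e$. Hence
\begin{equation}\label{eq:local}
\mathsf d^c_e\sV_e=[X^a_y,X_y^b]\sV_e=\sJ^c_e,\qquad\sum_c\mathsf d_e^c\sJ^c_e=\sum_aX_x^aX_y^a\sV_e=-\Delta_y\sV_e .
\end{equation}
Let $\omega_M$ be the restriction of $M$ to the oriented edges. The first identity gives
\begin{equation}\label{eq:W}
W^c_M=Q^c_M-\sJ^c(\omega_M),\qquad Q^c_M=\sum_{x,y}M(x,y)\,X^a_x\sH\;X^b_y\sH .
\end{equation}

Fix a scale $r=8^i\le m/100$ with $i\ge1$. For $z\in r\Z^2$ let $\chi_z(x)=\prod_{j=1,2}(1-|x_j-z_j|/r)_+$, so that $\sum_z\chi_z=1$. Let $\tilde\chi_z(x)=\min\{1,(3-|x-z|/r)_+\}$, and put
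\[
M_{r,z}(x,y)=\tfrac12\big(f(y)-f(x)\big)\big(\chi_z(x)\tilde\chi_z(y)+\tilde\chi_z(x)\chi_z(y)\big).
\]
This kernel vanishes unless $f$ is nonconstant on $z+\Lambda_{3r}$. There are $O(m^2/r^2)$ such boxes, and they all lie in $A$. We call $W^c_{M_{r,z}}$ the \emph{defect} of the box. The next lemma plays the role of the good box estimate in~\cite{DHY}. Its proof is given in Section~\ref{sec:box}.

\begin{lemma}\label{lem:box}
For every scale, box and boundary condition, $\E(W^c_{M_{r,z}})^2\le Cr^2/m^2$.
\end{lemma}

\subsection{Summing over the scales}

Let $M_r=\sum_zM_{r,z}$, and write $D_r^c,W_r^c,Q_r^c$ for the associated objects. By construction,
\begin{equation}\label{eq:Mr}
M_r(x,y)=f(y)-f(x)\ \text{ if }|x-y|\le r,\qquad M_r(x,y)=0\ \text{ if }|x-y|\ge4r.
\end{equation}
In particular $\omega_{M_r}=df$. By~\eqref{eq:adj} and~\eqref{eq:local}, every scale has the same correlation with the current:
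\begin{equation}\label{eq:WJ}
\sum_c\E[W^c_r\,\sJ^c(df)]=-\kappa .
\end{equation}
By~\eqref{eq:adj}, two defects of scale $r$ are orthogonal when $|z-z'|\ge7r$. So Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:WW}
\E(W^c_r)^2\le C .
\end{equation}
The correlation between different scales can be computed exactly.

\begin{lemma}\label{lem:cross}
For distinct scales $r<r'$ we have $\sum_c\E[W^c_rW^c_{r'}]=\kappa$.
\end{lemma}

\begin{proof}
By~\eqref{eq:adj}, \eqref{eq:W} and~\eqref{eq:WJ}, it suffices to show that $\sum_c\E[D_r^cQ_{r'}^c]=0$. For $e=(x,y)$ let $\phi_e=M_{r'}(y,\cdot)-M_{r'}(x,\cdot)$. This function is supported in $A$, and equals $-df_e$ at both endpoints of $e$. The mixed difference $\mu(e,e')=(d\phi_e)_{e'}$ is antisymmetric, and
\[
Q^c_{r'}=\sum_{e,e'}\mu(e,e')\,\sJ^a_e\sJ^b_{e'}.
\]
If $e$ and $e'$ are within distance $4r$, then all their endpoints are within distance $r'$, and $\mu(e,e')=0$ by~\eqref{eq:Mr}. So the terms of $D_r^cQ^c_{r'}$ in which each current is differentiated once all vanish. Writing $\Theta_e^{ij}=\mathsf d_e^i\sJ_e^j$, we are left with
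\[
D^c_rQ^c_{r'}=\sum_edf_e\,\big(\Theta^{ca}_e\,\sJ^b(d\phi_e)-\Theta^{cb}_e\,\sJ^a(d\phi_e)\big).
\]
Let $X_e=X_x+X_y$. By~\eqref{eq:ibp},
\[
\E[D^c_rQ^c_{r'}]=\sum_e(df_e)^2\,\E\big[X_e^a\Theta_e^{cb}-X^b_e\Theta_e^{ca}\big].
\]
The commutation relations give $[X_e^i,\mathsf d_e^j]=\sum_k\epsilon_{ijk}\mathsf d^k_e$ and $X^i_e\sJ_e^j=\sum_k\epsilon_{ijk}\sJ^k_e$. The last bracket therefore equals $2\Theta_e^{cc}-\Theta_e^{aa}-\Theta_e^{bb}$, which sums to zero over the cyclic permutations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annulus}]
Let $k$ be the number of scales, so that $k\ge C^{-1}\log m$, and let $\overline W{}^c=k^{-1}\sum_rW_r^c$. By~\eqref{eq:WJ}, \eqref{eq:WW} and Lemma~\ref{lem:cross},
\[
0\le\sum_c\E\big(\sJ^c(df)+\overline W{}^c\big)^2\le\sum_c\E\,\sJ^c(df)^2-2\kappa+\Big(1-\frac1k\Big)\kappa+\frac Ck .
\]
Since $|\kappa|\le C$, the right side of~\eqref{eq:spinwave} is at least $-C/k$.
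\end{proof}

\subsection{Proof of Lemma~\ref{lem:box}}\label{sec:box}

We may assume that $z+\Lambda_{3r}\subset A$. Call a real function \emph{admissible} if it is supported in this box and its gradient is $O(1/r)$. Let $\phi,\psi$ be admissible, let $s,s'\in\{\pm1\}$, and put $\gamma_x=e^{-s\psi(x)T^a}e^{-s'\phi(x)T^b}$. On an edge $e=(x,y)$,
\[
\gamma_x^{-1}\gamma_y=\exp\Big(-s\,d\psi_e\big(\cos\phi(x)\,T^a-s'\sin\phi(x)\,T^c\big)\Big)\exp\big(-s'd\phi_e\,T^b\big).
\]
Expanding $\sV_e(g_x,\gamma_x^{-1}\gamma_yg_y)$ to first order leaves an error $O(r^{-2})$ on each of $O(r^2)$ edges. Thus
\[
\sH(\gamma g)-\sH(g)=s\,\sJ^a(\cos\phi\,d\psi)+s'\sJ^b(d\phi)-ss'\,\sJ^c(\sin\phi\,d\psi)+O(1),
\]
where $\cos\phi$ and $\sin\phi$ are evaluated at the first endpoint of each edge. By the invariance of Haar measure, $\E\,e^{\sH(g)-\sH(\gamma g)}=1$.

Taking $\phi=0$ shows that $\E\,e^{\pm\sJ^a(d\psi)}\le C$ for each axis $a$. Applying the Cauchy--Schwarz inequality to the choices $(s,s')$ and $(-s,-s')$ shows that $\E\,e^{\pm\sJ^c(\sin\phi\,d\psi)}\le C$. In particular,
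\begin{equation}\label{eq:moments}
\E\,\sJ^a(d\psi)^4\le C,\qquad\E\,\sJ^c(\sin\phi\,d\psi)^2\le C .
\end{equation}

Let $M=M_{r,z}$ and $\hat f=(m/r)(f-f(z))$. The four functions $\chi_z$, $\tilde\chi_z$, $\hat f\chi_z$ and $\hat f\tilde\chi_z$ are admissible, and $(2m/r)M$ is a signed sum of four products $\phi(x)\psi(y)$ of them. Hence $(2m/r)Q^c_M$ is a signed sum of four products $\sJ^a(d\phi)\sJ^b(d\psi)$. The first bound in~\eqref{eq:moments} gives $\E(Q_M^c)^2\le Cr^2/m^2$.

Finally, take $\phi=\arcsin(\chi_z/2)$ and $\psi=\hat f\tilde\chi_z$. Since $\tilde\chi_z=1$ on every edge that meets the support of $\chi_z$,
\[
\omega_M(e)=\frac r{2m}\big(\chi_z(x)+\chi_z(y)\big)d\psi_e=\frac{2r}m\big(\sin\phi(x)\,d\psi_e+O(r^{-2})\big),
\]
and the error is present on only $O(r^2)$ edges. The second bound in~\eqref{eq:moments} gives $\E\,\sJ^c(\omega_M)^2\le Cr^2/m^2$. The lemma now follows from~\eqref{eq:W}. \qed

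\end{document}
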